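\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\n}{{\bf n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\sgn}{sgn}

\title[The Steklov spectrum and the regularity of the boundary]{The Steklov and Laplacian spectra of a surface and the regularity of its boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a simply connected surface with Lipschitz boundary $\Sigma$. We prove that the Steklov spectrum of $M$ determines the exact Sobolev regularity of $\Sigma$, whether $\Sigma$ is smooth and, for plane domains, whether $\Sigma$ is real-analytic. In particular, corners are audible. This follows from a necessary and sufficient condition involving the Steklov eigenvalues $\sigma_k$ and the eigenvalues $\lambda_k$ of the Laplacian on $\Sigma$: for each $r>1$, the boundary is of class $H^r$ if and only if $\int_1^\infty\delta(t)t^{2r-4}dt<\infty$, where $\delta(t)=\sum_{k\ge2}\bigl(\log_+(t/\sigma_k)-\log_+(t/\sqrt{\lambda_k})\bigr)\geq0$. The case $r=3/2$ characterizes the Weil--Petersson class among Lipschitz curves. For $r<3/2$ the topology is arbitrary, and we obtain a converse to the estimate $|\sigma_k-\sqrt{\lambda_k}|\le C$. The proofs rest on a determinant identity which measures how far the tangential derivative is from being skew-adjoint for the Dirichlet form.
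\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Lipschitz surface} we mean a relatively compact domain $M$ in a smooth Riemannian surface, whose boundary $\Sigma$ is nonempty and locally a Lipschitz graph. Bounded Lipschitz domains in the plane are the main example. The Steklov problem
\[
\begin{cases}
\Delta u=0&\text{in }M,\\
\frac{\partial u}{\partial\n}=\sigma u&\text{on }\Sigma,
\end{cases}
\]
understood in the weak sense, has eigenvalues $0=\sigma_1<\sigma_2\le\cdots\nearrow\infty$, listed with multiplicity. The surveys \cite{GP,CGGS} describe the subject. We write $0=\lambda_1\le\lambda_2\le\cdots$ for the eigenvalues of the Laplacian on $\Sigma$. They depend only on the lengths of the components of $\Sigma$.

\subsection{The Dirichlet-to-Neumann map and spectral asymptotics}
Let $\mathcal Hu$ denote the harmonic extension of a function $u$ on $\Sigma$. The numbers $\sigma_k$ form the spectrum of the Dirichlet-to-Neumann map $Du=\partial_\n\mathcal Hu$. The more regular $\Sigma$ is, the closer they are to $\sqrt{\lambda_k}$. For every Lipschitz surface \cite{KLP},
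\begin{equation}\label{eq:weyl}
\sigma_k\sim\sqrt{\lambda_k}\sim\pi k/|\Sigma|.
\end{equation}
Provenzano and Stubbe \cite{PS}, for Euclidean domains, and Colbois, Girouard and Hassannezhad \cite{CGH}, for Riemannian manifolds, proved in all dimensions that
\begin{equation}\label{eq:CGH}
|\sigma_k-\sqrt{\lambda_k}|\le C\qquad\text{for each }k,
\end{equation}
with $C$ controlled by the curvature near $\Sigma$. This holds for $C^{1,1}$ boundaries \cite{GKLP}. On surfaces, the difference is $O(k^{-\infty})$ in the smooth case \cite{Roz,Ed1,GPPS} and exponentially small in the real-analytic case \cite{PST}.

\subsection{Main results}
These results all go from the geometry to the spectrum. Our aim is to go in the opposite direction, and to find out exactly what the distance between the two spectra measures.

We say that $\Sigma$ is \emph{of class $H^r$} if the arclength parametrization of each component belongs to the Sobolev space $H^r$ in smooth charts. A Lipschitz boundary is of class $H^1$, a $C^{1,\beta}$ boundary is of class $H^r$ for $r<1+\beta$, and a polygon is of class $H^r$ exactly when $r<3/2$.

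\begin{theorem}\label{thm:hear}
Let $M_1$ and $M_2$ be Lipschitz surfaces with the same Steklov spectrum, and let $1<r<3/2$. Then $\Sigma_1$ is of class $H^r$ if and only if $\Sigma_2$ is. If $M_1$ and $M_2$ are simply connected, this holds for every $r>1$, so that $\Sigma_1$ is smooth if and only if $\Sigma_2$ is. If they are simply connected plane domains, then $\Sigma_1$ is real-analytic if and only if $\Sigma_2$ is.
\end{theorem}

The shape itself is not audible: Hu, Shi and Tang \cite{HST} constructed noncongruent strictly convex plane domains with the same Steklov spectrum.

Theorem \ref{thm:hear} comes from an explicit criterion. For $t>0$, define the \emph{defect}
\[
\delta(t)=\sum_{\sigma_k>0}\log_+\frac{t}{\sigma_k}-\sum_{\lambda_k>0}\log_+\frac{t}{\sqrt{\lambda_k}},
\]
where $\log_+=\max\{\log,0\}$. When $\Sigma$ is connected, $\delta(t)$ is the integral over $(0,t)$ of the difference of the two counting functions, with respect to $d\tau/\tau$. Our main theorem is the following.

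\begin{theorem}\label{thm:main}
Let $M$ be a simply connected Lipschitz surface. Then $\delta\geq0$, and for each $r>1$,
\begin{equation}\label{eq:main}
\Sigma\text{ is of class }H^r\quad\Longleftrightarrow\quad\int_1^\infty\delta(t)\,t^{2r-4}\,dt<\infty.
\end{equation}
\end{theorem}

Below the exponent $3/2$ the topology plays no role.

\begin{theorem}\label{thm:topology}
Let $M$ be any Lipschitz surface and let $1<r<3/2$. Then $\Sigma$ is of class $H^r$ if and only if $\int_1^\infty|\delta(t)|\,t^{2r-4}\,dt<\infty$.
\end{theorem}

This gives a converse to \eqref{eq:CGH}, and shows that any power saving in \eqref{eq:weyl} forces the boundary to be better than $H^1$.

\begin{corollary}\label{cor:converse}
Let $M$ be a Lipschitz surface such that $\sigma_k-\sqrt{\lambda_k}=O(k^\vartheta)$, where $0\le\vartheta<1$. Then $\Sigma$ is of class $H^r$ for each $r<(3-\vartheta)/2$. In particular, \eqref{eq:CGH} implies that $\Sigma$ is of class $H^r$ for each $r<3/2$.
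\end{corollary}

The last assertion is optimal, see Example \ref{ex:square}.

\subsection{Discussion and previous results}
That the remainder in \eqref{eq:weyl} should reflect the smoothness of $\Sigma$ was anticipated in \cite[Section 1.2]{GP}, and the question of how far the hypotheses for \eqref{eq:CGH} can be relaxed was raised in \cite{GKLP}. Theorem \ref{thm:main} is modelled on the results for Hill's equation which read the regularity of a potential from its spectral gaps \cite{MO,Tru}.

The closest earlier work concerns the Steklov zeta function of a simply connected plane domain which is \emph{assumed} to be smooth. For perimeter $2\pi$, Edward \cite{Ed1} expressed $\sum(\sigma_k^2-\lambda_k)$ as a Sobolev norm of the reciprocal of the conformal factor. Jollivet and Sharafutdinov estimated the higher zeta invariants from below, deduced that smooth isospectral families are compact \cite{JS1}, and compared the zeta function with that of the disk \cite{JS2}. See \cite{JW} for compactness in the multiply connected case. For smooth boundaries one has $\sum_{k\ge2}(\sigma_k^s-\lambda_k^{s/2})=s^2\int_0^\infty\delta(t)t^{s-1}dt$, so these invariants are moments of $\delta$. Theorem \ref{thm:main} treats all moments of order $s>-1$, in both directions, and its only a priori assumption is that $\Sigma$ is Lipschitz.

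The inequality $\delta\ge0$ is a product form of the inequalities of Hersch, Payne and Schiffer \cite{HPS}, and we claim no novelty for it. Their idea of using harmonic conjugation appears here in the symplectic form due to Nag and Sullivan \cite{NS}; see \cite{BJ} for the analogous matrix inequality. It shows that the $\sigma_k$ are the \emph{singular values} of the tangential derivative acting on the Dirichlet space of $M$, while the $\sqrt{\lambda_k}$ are the moduli of its \emph{eigenvalues}. The new step is Proposition \ref{prop:key}, which shows that averages of $\delta$ are comparable to squared Hilbert--Schmidt norms of commutators, without any smallness assumption.

\begin{rem}
Our method is two-dimensional. We also do not know whether smoothness is audible among Lipschitz surfaces of arbitrary topology. The criterion \eqref{eq:main} does not extend to them when $r\ge3/2$, see Example \ref{ex:cylinder}.
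\end{rem}

\subsection{Corners, smoothness and analyticity}
For curvilinear polygons, $\sigma_k$ is known up to an error $O(k^{-\epsilon})$ by the work of Levitin, Parnovski, Polterovich and Sher \cite{LPPS}; see also \cite{GMW}. Some corners leave no trace in these asymptotics. Whether the spectrum nevertheless distinguishes convex polygons from smooth simply connected domains was studied in \cite{DGMRV}, where this is proved for triangles and quadrilaterals. The case $r=3/2$ of Theorem \ref{thm:main} answers the question in general. By a theorem of Bishop \cite{Bis}, a chord-arc curve is of class $H^{3/2}$ exactly when it is a Weil--Petersson curve.

\begin{corollary}\label{cor:WP}
Let $M$ be a simply connected Lipschitz domain in the plane. Then $\Sigma$ is a Weil--Petersson curve if and only if $\int_1^\infty\delta(t)\,dt/t<\infty$. If $\Sigma$ has a corner, then $M$ is not Steklov isospectral to any simply connected domain of class $C^{1,\beta}$ with $\beta>1/2$.
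\end{corollary}

At the other end of the scale, the criterion takes a simpler form.

\begin{theorem}\label{thm:smooth}
Let $M$ be a simply connected Lipschitz surface.
\begin{enumerate}
\item The boundary is smooth if and only if
\[
\sigma_k-\sqrt{\lambda_k}=O(k^{-\infty})\qquad\text{and}\qquad\prod_{k\geq2}\frac{\sigma_k}{\sqrt{\lambda_k}}=1.
\]
\item If $M$ is a plane domain, its boundary is real-analytic if and only if $\sigma_k-\sqrt{\lambda_k}=O(e^{-ck})$ for some $c>0$ and the same product equals $1$.
\end{enumerate}
\end{theorem}

The necessity of these conditions is known, the product formula being the determinant formula of Edward and Wu \cite{EW}. What is new is their sufficiency.

\subsection*{Plan of the paper}
In Section \ref{sec:prelim} we encode the Dirichlet form of $M$ in a bounded operator $A$ and relate $A$ to the Riemann map and to the Cauchy integral. Section \ref{sec:det} contains the determinant identity and the resulting two-sided estimate of $\delta$. Theorems \ref{thm:main} and \ref{thm:topology} are proved in Section \ref{sec:proof}, and Theorems \ref{thm:smooth} and \ref{thm:hear} in Section \ref{sec:smooth}. Section \ref{sec:examples} examines the hypotheses through examples. Two elementary estimates are postponed to an appendix.

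\section{Preliminaries from conformal geometry}\label{sec:prelim}

In this section and the next, $M$ is simply connected. Isothermal coordinates on a neighbourhood of $\overline M$ allow us to assume that $M\subset\C$, with metric $e^{2\omega}|dz|^2$ and $\omega$ smooth. Rescaling the metric only dilates the variable $t$ in $\delta$, so we assume $|\Sigma|=2\pi$. Then $\sqrt{\lambda_k}=\lfloor k/2\rfloor$.

Let $\T=\R/2\pi\Z$ and let $\gamma:\T\to\Sigma$ be a positively oriented arclength parametrization, so that $|\gamma'|=e^{-\omega\circ\gamma}$. We use $\gamma$ to identify $\Sigma$ with $\T$. Functions are complex-valued.

\subsection{The Riemann map}
Let $f$ be a conformal map from the unit disk onto $M$. Define the increasing homeomorphism $\phi$ of $\T$ by
\[
\gamma(x)=f(e^{i\phi(x)}).
\]
We need the following classical properties of Lipschitz domains.
\begin{itemize}
\item[(L1)] The integral $\int_M|\nabla\mathcal Hu|^2$ is comparable to the square of the $H^{1/2}$ seminorm of $u$ (the trace theorem).
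\item[(L2)] The map $f$ is H\"older continuous up to the boundary, $\phi$ and $\phi^{-1}$ are absolutely continuous, and $\log f'$ belongs to the Hardy space of exponent one \cite{Pom}. Moreover $\phi'\in L^2$ \cite{Dah}.
\item[(L3)] The Rellich estimate $\|Du\|_{L^2}\le C\|u'\|_{L^2}$ holds for $u\in H^1$ \cite{JK}.
\end{itemize}
We also use two standard properties of Sobolev spaces.
\begin{itemize}
\item[(S1)] For $\tau>0$, a smooth function of an element of $H^\tau\cap L^\infty$ belongs to $H^\tau$. For $0<\tau\le1$, so does a Lipschitz function of an element of $H^\tau$ \cite{RS}.
\item[(S2)] If $\phi$ is a $C^1$ diffeomorphism of $\T$ with $\phi'\in H^\beta$ and $\beta>1/2$, then composition with $\phi$ and with $\phi^{-1}$ is bounded on $H^\tau$ for $-\beta\le\tau\le\beta+1$. See \cite{IKT} for $\tau\ge0$; the other cases follow by duality.
\end{itemize}

\subsection{The Dirichlet form}
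Let $\dot H^\tau=H^\tau(\T)/\C$, with squared norm $\sum_{j\neq0}|j|^{2\tau}|\hat u(j)|^2$. Unless stated otherwise, operators act on $\dot H^{1/2}$, whose inner product is written $\la\cdot,\cdot\ra$. Their matrices are taken in the orthonormal basis $e_j=|j|^{-1/2}e^{ijx}$, $j\neq0$. Put
\[
Ne_j=|j|e_j,\qquad Se_j=\sgn(j)e_j,\qquad Vu=u\circ\phi,
\]
and define $A$ by
\[
\la Au,u\ra=\frac1{2\pi}\int_M|\nabla\mathcal Hu|^2.
\]
By (L1), $A$ is positive, bounded and invertible. Let $\kappa=\|A\|$. Conformal invariance of the Dirichlet integral shows that $V$ is an isomorphism and that $V^*AV=I$. Finally, let
\[
J=VSV^{-1}.
\]
Up to a factor $i$, this is harmonic conjugation in $M$. In particular, $Ju=u$ if and only if $\mathcal Hu$ is holomorphic.

\begin{lemma}\label{lem:A}
\begin{enumerate}
\item The eigenvalues of $A^{-1/2}N^{-1}A^{-1/2}$ are the numbers $1/\sigma_k$, $k\ge2$.
\item One has $A^{-1}=VV^*=SAS$ and $J=SA$. Consequently $\|A^{-1}\|=\kappa$ and $\kappa^{-1}\sqrt{\lambda_k}\le\sigma_k\le\kappa\sqrt{\lambda_k}$.
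\item The operator $J$ is bounded on $\dot H^\tau$ for $0\le\tau\le1$.
\item If $\psi:=\log\phi'+\omega\circ\gamma$ belongs to $L^2$, then for some constant $c\ne0$,
\begin{equation}\label{eq:tangent}
\gamma'=c\exp\bigl(i\phi-\omega\circ\gamma-J\psi\bigr),
\end{equation}
where $J\psi$ is taken purely imaginary.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\la N^{-1}u,u\ra=\frac1{2\pi}\min_c\int_\T|u-c|^2$, this is the min-max principle.

(2) The form $\la Su,v\ra=\frac1{2\pi i}\int_\T u'\bar v$ is invariant under reparametrization, so $V^*SV=S$. Hence $A^{-1}=VV^*=VSV^{-1}S=JS$. As $J^2=I$, we get $A=SJ$ and $SAS=JS=A^{-1}$.

(3) Green's formula gives $NA=D$. By (L3), $A$ is bounded on $\dot H^1$. Being self-adjoint on $\dot H^{1/2}$, it is also bounded on the dual space $\dot H^0$. Interpolate, and recall that $J=SA$.

(4) Since $\phi'\in L^2$, the map $u\mapsto u\circ\phi^{-1}$ is bounded from $L^2$ to $L^1$. By density and (3), the relation $(Ju)\circ\phi^{-1}=S(u\circ\phi^{-1})$ therefore holds for each $u\in L^2$, modulo constants. Now $\gamma'=ie^{i\phi}\phi'f'(e^{i\phi})$, so $\log|f'(e^{i\phi})|=-\psi$. By (L2), $i\arg f'=S\log|f'|$ on the circle, modulo constants. Thus $i\arg f'(e^{i\phi})=-J\psi$ modulo constants, which gives \eqref{eq:tangent}.
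\end{proof}

\subsection{Two logarithmic kernels}
The first kernel recovers $\phi$ from $A$. Let
\[
L(x,y)=\log\left|\frac{e^{i\phi(x)}-e^{i\phi(y)}}{e^{ix}-e^{iy}}\right|.
\]
The H\"older continuity of $f$ gives $|L(x,y)|\le C(1+|\log|e^{ix}-e^{iy}||)$, so $L\in L^2(\T^2)$.

\begin{lemma}\label{lem:L}
For $j,k\neq0$ one has $(A^{-1}-I)_{jk}=-2\sqrt{|jk|}\,\hat L(j,-k)$. Moreover, the function $v(x)=\frac1{2\pi}\int_\T L(x,y)\,dy$ belongs to $H^1$.
\end{lemma}

\begin{proof}
From $A^{-1}=VV^*$ we obtain
\[
(A^{-1})_{jk}=\sqrt{|jk|}\sum_{n\ne0}\frac1{|n|}\,\widehat{e^{in\phi}}(j)\,\overline{\widehat{e^{in\phi}}(k)}.
\]
Insert the Abel sum $\sum_{n\neq0}|n|^{-1}e^{in(\theta-\theta')}=-2\log|e^{i\theta}-e^{i\theta'}|$, using dominated convergence. Subtracting the same identity for $\phi(x)=x$ gives the first claim.

Next, let $h=\phi^{-1}$. Then $v(h(\theta))=\frac1{2\pi}\int_\T\log|e^{i\theta}-e^{i\theta'}|\,h'(\theta')\,d\theta'$. Its $n$-th Fourier coefficient is $-\widehat{h'}(n)/(2|n|)$ for $n\ne0$. Therefore $v=-\frac i2J(x-\phi)$ modulo constants, and $v\in H^1$ by (L2) and Lemma \ref{lem:A}(3).
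\end{proof}

The second kernel controls $A$ in terms of $\gamma$. Let
\[
K(x,y)=\frac{\gamma(x)-\gamma(y)}{e^{ix}-e^{iy}}.
\]
The complement of the diagonal in $\T^2$ is an annulus, around which the numerator and the denominator both have winding number one. Hence $K$ has a continuous logarithm there. This logarithm is symmetric, since $\log K(x,y)-\log K(y,x)$ is constant and antisymmetric. Near a point of the diagonal, $\Sigma$ is a Lipschitz graph, so $K$ takes its values in a compact subset of an open half-plane bounded by a line through $0$. It follows that $\log K$ is bounded and is, near each point of $\T^2$, a smooth function of $K$.

\begin{lemma}\label{lem:cauchy}
Let $Ue_j=U_je_j$, where $|U_j|=1$ and $U_{-j}=\overline{U_j}$. Then
\[
\|[U,A]\|_{\HS}^2\le C\sum_{j,k\neq0}|U_j-U_k|^2\,|jk|\,\bigl|\widehat{\log K}(j,-k)\bigr|^2,
\]
where $C$ does not depend on $U$.
\end{lemma}

\begin{proof}
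For $u\in\dot H^{1/2}$, let $\Pi u$ be the trace on $\Sigma$ of the Cauchy integral
\[
\frac1{2\pi i}\int_\Sigma\frac{u(\zeta)}{\zeta-z}\,d\zeta=\mathcal Hu(z)+\frac1\pi\int_M\frac{\bar\partial\mathcal Hu(\zeta)}{\zeta-z}\,d^2\zeta,\qquad z\in M.
\]
The Beurling transform is bounded on $L^2(\C)$, so $\Pi$ is bounded by (L1). It is a projection onto $\ker(J-I)$. If $u$ is a trigonometric polynomial, Plemelj's formula reads
\[
\Pi u(x)=u(x)+\frac1{2\pi i}\int_\T\frac{u(y)-u(x)}{\gamma(y)-\gamma(x)}\gamma'(y)\,dy.
\]
For the unit circle this operator is $P_+=(I+S)/2$. Subtracting and integrating by parts, we find
\[
(\Pi-P_+)u(x)=-\frac1{2\pi i}\int_\T u'(y)\log K(x,y)\,dy.
\]
Thus $|(\Pi-P_+)_{jk}|=\sqrt{|jk|}\,|\widehat{\log K}(j,-k)|$, and the sum in the statement equals $\|[U,\Pi]\|_{\HS}^2$.

The operator $Q=(I+J)/2$ is another projection onto $\ker(J-I)$, so $\Pi Q=Q$ and $(I-Q)\Pi=0$. Hence
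\[
[U,Q]=(I-Q)UQ-QU(I-Q),\qquad (I-Q)UQ=(I-Q)[U,\Pi]Q.
\]
Complex conjugation commutes with $U$ and exchanges $Q$ and $I-Q$. The two terms of $[U,Q]$ therefore have the same Hilbert--Schmidt norm. We conclude by noting that $[U,A]=2S[U,Q]$.
\end{proof}

\section{A determinant identity and its application}\label{sec:det}

For nonincreasing nonnegative sequences, write $a\prec b$ if $a_1\cdots a_n\le b_1\cdots b_n$ for all $n$. This implies $\sum\varphi(a_n)\le\sum\varphi(b_n)$ for $\varphi(a)=\log_+a$ and for $\varphi(a)=\log(1+a^2)$. Let $s(T)$ be the sequence of singular values of a compact operator $T$, and let $m\geq 1$ be an integer. We use three classical inequalities:
\begin{itemize}
\item (Weyl \cite{Sim}) the moduli of the eigenvalues of $T$ form a sequence $\prec s(T)$;
\item (Horn \cite{Sim}) $s(T^m)\prec s(T)^m$;
\item (Araki \cite{Ara}) $s(PGP)^m\prec s(P^mG^mP^m)$ if $P,G\ge0$ and $G$ is compact.
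\end{itemize}

\subsection{The identity}
The next lemma uses no geometry.

\begin{lemma}\label{lem:det}
Let $A$ be any bounded positive invertible operator with $SAS=A^{-1}$, and let $\kappa=\|A\|$. Let $G\geq0$ be a Hilbert--Schmidt operator commuting with $S$. Put
\[
X=iSG,\qquad T=A^{1/2}XA^{-1/2},\qquad U=(I-X)(I+X)^{-1}.
\]
Then $(T^*T)^{1/2}=A^{-1/2}GA^{-1/2}$, and the number
\[
\Psi(G,A)=\log\det(I+T^*T)-\log\det(I+G^2)
\]
satisfies
\[
\frac1{8\kappa^2}\|[U,A]\|_{\HS}^2\le\Psi(G,A)\le\frac{\kappa^4}8\|[U,A]\|_{\HS}^2.
\]
\end{lemma}

\begin{proof}
The first claim follows from
\[
T^*T=A^{-1/2}G\,(SAS)\,GA^{-1/2}=(A^{-1/2}GA^{-1/2})^2.
\]
Let $Y=I+T^*T$ and $W=Y^{-1/2}(T+T^*)Y^{-1/2}$. Then
\[
I\pm W=Y^{-1/2}(I\pm T)^*(I\pm T)Y^{-1/2}.
\]
For any $T$ of finite rank, multiplying these two equalities gives
\[
\det(I-W^2)=\frac{|\det(I-T^2)|^2}{\det(I+T^*T)^2}.
\]
Both sides are continuous in $T$ for the Hilbert--Schmidt norm, so the formula holds for our $T$. Since $T^2$ is similar to $X^2=-G^2$, we obtain the identity
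\begin{equation}\label{eq:identity}
\Psi(G,A)=-\tfrac12\log\det(I-W^2).
\end{equation}

Let $Z=A+X^*AX$. Because $X^*=-X$, we have $Y=A^{-1/2}ZA^{-1/2}$ and $T+T^*=A^{-1/2}[A,X]A^{-1/2}$. The unitary operator $Z^{1/2}A^{-1/2}Y^{-1/2}$ therefore conjugates $W$ to $Z^{-1/2}[A,X]Z^{-1/2}$. From $\kappa^{-1}\le A\le\kappa$ we get
\[
\kappa^{-1}(I+G^2)\le Z\le\kappa(I+G^2)
\]
and
\[
Z\pm[A,X]=(I\pm X)^*A(I\pm X)\ge\kappa^{-1}(I+G^2)\geq\kappa^{-2}Z.
\]
Each eigenvalue $w$ of $W$ thus satisfies $|w|\le1-\kappa^{-2}$, whence $w^2\le-\log(1-w^2)\le\kappa^2w^2$. By \eqref{eq:identity},
\[
\tfrac12\|W\|_{\HS}^2\le\Psi(G,A)\le\tfrac12\kappa^2\|W\|_{\HS}^2.
\]
Finally, $[U,A]=2(I+X)^{-1}[A,X](I+X)^{-1}$, and $I+X$ is normal with modulus $(I+G^2)^{1/2}$. By the bounds on $Z$, the norms $\|W\|_{\HS}$ and $\frac12\|[U,A]\|_{\HS}$ differ by a factor of at most $\kappa$.
\end{proof}

\subsection{Two-sided control of the defect}
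We return to the operator $A$ of Section \ref{sec:prelim}. For an odd integer $m\geq1$ and $t>0$, let
\[
\Phi_m(t)=\sum_{k\ge2}\log\Bigl(1+\frac{t^{2m}}{\sigma_k^{2m}}\Bigr)-\sum_{k\geq2}\log\Bigl(1+\frac{t^{2m}}{\lambda_k^{m}}\Bigr).
\]
Both series converge by Lemma \ref{lem:A}(2). Apply the formula $\varphi(y)=\int_\R\varphi''(u)(y-u)_+\,du$ to $\varphi(y)=\log(1+e^{2my})$. It shows that $\Phi_m$ is an average of $\delta$:
\begin{equation}\label{eq:average}
\Phi_m(t)=\int_0^\infty\delta(\tau)\,p_m(t/\tau)\,\frac{d\tau}\tau,\qquad p_m(u)=\frac{4m^2u^{2m}}{(1+u^{2m})^2}.
\end{equation}
Let $U_{m,t}$ be the operator $U$ of Lemma \ref{lem:det} for $G=t^mN^{-m}$. Its eigenvalue on $e_j$ is $U_j=(j^m-it^m)/(j^m+it^m)$. Hence
\begin{equation}\label{eq:mu}
\mu_{jk}(t):=|U_j-U_k|^2=\frac{4t^{2m}(j^m-k^m)^2}{(j^{2m}+t^{2m})(k^{2m}+t^{2m})}
\end{equation}
and $\|[U_{m,t},A]\|_{\HS}^2=\sum_{j,k}\mu_{jk}(t)|A_{jk}|^2$.

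\begin{proposition}\label{prop:key}
One has $\delta\geq0$. For each odd $m\geq1$ and each $t>0$,
\[
\frac1{8\kappa^2}\|[U_{m,t},A]\|_{\HS}^2\le\Phi_m(t)\le\frac{m^2\kappa^{6m}}8\|[U_{m,t},A]\|_{\HS}^2.
\]
\end{proposition}

\begin{proof}
Let $G=tN^{-1}$ and $T=A^{1/2}(iSG)A^{-1/2}$. By Lemmas \ref{lem:A} and \ref{lem:det}, the singular values of $T$ are the numbers $t/\sigma_k$, $k\ge2$. Its eigenvalues are $it/j$, $j\ne0$, and their moduli are the numbers $t/\sqrt{\lambda_k}$. Weyl's inequality gives $\delta(t)\geq0$.

Since $m$ is odd, $T^m=\pm A^{1/2}(iSG^m)A^{-1/2}$. Horn's inequality gives $\Psi(G^m,A)\le\Phi_m(t)$. Araki's inequality, with $P=A^{-1/2}$, gives $\Phi_m(t)\le\Psi(G^m,A^m)$. As $SA^mS=A^{-m}$, Lemma \ref{lem:det} applies to both $A$ and $A^m$. It remains to use
\[
\|[U_{m,t},A^m]\|_{\HS}\le m\kappa^{m-1}\|[U_{m,t},A]\|_{\HS}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:moment}
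Let $s\in\R$ and let $m$ be odd with $2m>|s|$. Then $\int_1^\infty\delta(t)t^{s-1}dt$ is finite if and only if $\int_0^\infty\|[U_{m,t},A]\|_{\HS}^2\,t^{s-1}dt$ is finite.
\end{corollary}

\begin{proof}
By \eqref{eq:average} and Tonelli's theorem,
\[
\int_0^\infty\Phi_m(t)t^{s-1}dt=\int_0^\infty p_m(u)u^{s-1}du\cdot\int_0^\infty\delta(t)t^{s-1}dt.
\]
The first factor is finite and positive, and $\delta$ is continuous and vanishes near $0$. Now apply Proposition \ref{prop:key}.
\end{proof}

To use this corollary we need two elementary estimates, which are proved in the appendix.

\begin{lemma}\label{lem:weight}
Let $s>-1$, let $m$ be odd with $2m>|s|$, and put $w_{jk}=\int_0^\infty\mu_{jk}(t)t^{s-1}dt$. There are constants $c,C>0$ such that
\[
|jk|\,w_{jk}\le C(|j|+|k|)^{2+s}\quad\text{for all }j,k\ne0,\qquad
w_{jk}\ge c\,(|j|^s+|k|^s)\quad\text{if }jk<0.
\]
\end{lemma}

\begin{lemma}\label{lem:sum}
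For each $n\in\Z$,
\[
\sum_{\substack{j+k=n\\ jk\ne0}}\frac1{|jk|(|j|^s+|k|^s)}\le C_s(1+|n|)^{-1-s}\cdot
\begin{cases}1&\text{if }-1<s<0,\\ \log(2+|n|)&\text{if }s>0.\end{cases}
\]
\end{lemma}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality $\delta\ge0$ is part of Proposition \ref{prop:key}. Fix $r>1$ and put
\[
\alpha=r-1>0,\qquad s=2r-3=2\alpha-1>-1.
\]
Choose an odd $m$ with $2m>|s|$.

\smallskip
\noindent\textbf{Part a}. Suppose that $\gamma\in H^r$. We have
\[
K(x,y)=\sum_{n\ne0}\hat\gamma(n)\frac{e^{inx}-e^{iny}}{e^{ix}-e^{iy}}.
\]
Up to sign, the $n$-th quotient is a sum of $|n|$ distinct characters $e^{i(jx+ky)}$ with $j+k=n-1$ and $|j|,|k|\le|n|$. Therefore
\[
\|K\|^2_{H^{r-1/2}(\T^2)}\le C\sum_n|n|^{2r}|\hat\gamma(n)|^2<\infty.
\]
Since $\log K$ is locally a smooth function of the bounded function $K$, (S1) gives $\log K\in H^{r-1/2}(\T^2)$. By Lemmas \ref{lem:cauchy} and \ref{lem:weight}, and because $2+s=2r-1$,
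\[
\int_0^\infty\|[U_{m,t},A]\|_{\HS}^2\,t^{s-1}dt\le C\sum_{j,k}(|j|+|k|)^{2r-1}\bigl|\widehat{\log K}(j,-k)\bigr|^2<\infty.
\]
By Corollary \ref{cor:moment}, the integral in \eqref{eq:main} converges.

\smallskip
\noindent\textbf{Part b}. Suppose from now on that the integral in \eqref{eq:main} converges. Corollary \ref{cor:moment} and Lemma \ref{lem:weight} give
\[
\sum_{jk<0}(|j|^s+|k|^s)|A_{jk}|^2<\infty.
\]
The entries of $A$ with $jk<0$ form the matrix of $B=\frac12(A-SAS)=\frac12(A-A^{-1})$. Thus $N^{s/2}B$ is Hilbert--Schmidt. Since
\begin{equation}\label{eq:AB}
A-I=B\cdot2A(A+I)^{-1},\qquad A^{-1}-I=-(A-I)A^{-1},
\end{equation}
we conclude that
\begin{equation}\label{eq:HS}
N^{\alpha-1/2}(A-I)\ \text{ and }\ N^{\alpha-1/2}(A^{-1}-I)\ \text{ are Hilbert--Schmidt.}
\end{equation}
Put $F=J-S=S(A-I)$. By \eqref{eq:HS} and the self-adjointness of $A$, for each $\alpha'\le\alpha$ the operators
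\begin{equation}\label{eq:F}
F:\dot H^{1/2}\to\dot H^{\alpha'}\quad\text{and}\quad F:\dot H^{1-\alpha'}\to\dot H^{1/2}\quad\text{are Hilbert--Schmidt.}
\end{equation}

\smallskip
\noindent\textbf{Part c}. We prove that $\log\phi'\in H^\alpha$.

\emph{The case $\alpha<1/2$, and a first step when $\alpha>1/2$.} If $\alpha<1/2$, let $\beta=\alpha$. If $\alpha>1/2$, choose $\beta$ with $1/2<\beta<\min\{\alpha,1\}$. By \eqref{eq:HS}, Lemma \ref{lem:L} and the symmetry of $L$,
\[
\sum_{jk\ne0}|jk|(|j|^s+|k|^s)|\hat L(j,k)|^2<\infty.
\]
Let $c_n$ be the sum of $|\hat L(j,k)|$ over the pairs with $j+k=n$ and $jk\ne0$. The Cauchy--Schwarz inequality and Lemma \ref{lem:sum} give $\sum_n(1+|n|)^{2\beta}c_n^2<\infty$. The Fourier modes of $L$ with $jk=0$ add up to $v(x)+v(y)$ plus a constant, and $v\in H^1$. Hence, for almost every $\epsilon$, the function $x\mapsto L(x,x+\epsilon)$ lies in a fixed bounded subset of $H^\beta$. As $\epsilon\to0$, it converges almost everywhere to $\log\phi'$. Thus $\log\phi'\in H^\beta$, which settles the case $\alpha<1/2$.

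\emph{The case $\alpha=1/2$.} The homeomorphism $\phi$ is quasisymmetric because $V$ is bounded on $\dot H^{1/2}$ \cite{NS}. For such homeomorphisms, $V-SVS$ is Hilbert--Schmidt if and only if $\phi$ belongs to the Weil--Petersson class \cite{TT,HS}. By Shen's theorem \cite{She}, this is the case if and only if $\phi$ is absolutely continuous and $\log\phi'\in H^{1/2}$. Here $SVS=(V^*)^{-1}=AV$, so $V-SVS=(I-A)V$ is Hilbert--Schmidt by \eqref{eq:HS}.

\emph{The case $\alpha>1/2$.} By the first step, $\phi$ is a $C^1$ diffeomorphism with $\phi'\in H^\beta$ for some $\beta>1/2$. We show that whenever this holds with $\beta<\alpha$, then $\phi'\in H^{\alpha'}$ for $\alpha'=\min\{\alpha,\beta+1\}$. Finitely many iterations and (S1) then give $\log\phi'\in H^\alpha$.

Let $a=\phi'\circ\phi^{-1}$ and $\partial=d/dx$. Then $V^{-1}\partial V=a\partial$. Since $S$ commutes with $\partial$, we have $[J,\partial]=[F,\partial]$. On trigonometric polynomials, modulo constants, this reads
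\[
[S,a\partial]=V^{-1}F\partial V-V^{-1}\partial FV.
\]
The exponents $2-\alpha'$ and $\alpha'-1$ lie in $[-\beta,\beta+1]$. By \eqref{eq:F} and (S2), the first term on the right is Hilbert--Schmidt from $\dot H^{2-\alpha'}$ to $\dot H^{1/2}$, and the second from $\dot H^{1/2}$ to $\dot H^{\alpha'-1}$.

Let $y_{jk}$ be the $j$-th Fourier coefficient of $[S,a\partial]e^{ikx}$. Then $y_{jk}$ is the sum of two families which are square-summable with the weights $|j||k|^{2\alpha'-4}$ and $|j|^{2\alpha'-2}|k|^{-1}$ respectively. When $1/2\le|j/k|\le2$, both weights are comparable to $(|j|+|k|)^{2\alpha'-3}$. On the other hand,
\[
y_{jk}=ik\,(\sgn j-\sgn k)\,\hat a(j-k).
\]
For each $n\ge2$ there are at least $cn$ pairs $j>0>k$ with $j-k=n$ and $1/2\le|j/k|\le2$. Hence
\[
\sum_{n\geq2}n\cdot n^{2\alpha'-3}\cdot n^2\,|\hat a(n)|^2<\infty.
\]
As $a$ is real, $a\in H^{\alpha'}$. By (S2), $\phi'=a\circ\phi\in H^{\alpha'}$.

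\smallskip
\noindent\textbf{Part d}. It remains to pass from $\phi$ to $\gamma$. The operator $J$ preserves $\dot H^\tau$ for $0\le\tau\le\alpha$. For $\tau\le1$ this is Lemma \ref{lem:A}(3), and for $1<\tau\le\alpha$ it follows from $J=S+F$ and \eqref{eq:F}. Also $\phi$ is locally in $H^{\max\{\alpha,1\}}$, by (L2) and Part c.

Suppose that $\gamma\in H^\beta$ for some $\beta\geq1$, as is the case for $\beta=1$. Let $\tau=\min\{\alpha,\beta\}$. Then $\psi=\log\phi'+\omega\circ\gamma\in H^\tau$. The exponent in \eqref{eq:tangent} is therefore locally in $H^\tau$, and its real part is bounded. By (S1), $\gamma'\in H^\tau$, that is, $\gamma\in H^{\tau+1}$. After finitely many steps we reach $\gamma\in H^{\alpha+1}=H^r$.
\end{proof}

The case of arbitrary topology reduces to the previous one by bracketing in a collar.

\begin{proof}[Proof of Theorem \ref{thm:topology}]
Let $\Sigma^1,\dots,\Sigma^b$ be the components of $\Sigma$. Map an annular neighbourhood of $\Sigma^i$ conformally into the plane, with $M$ on the bounded side of the image of $\Sigma^i$. Let $M^i$ be the domain enclosed by this image, with the conformal factor extended smoothly. Then $M^i$ is a simply connected Lipschitz surface which is isometric to $M$ near $\Sigma^i$. Let $\delta_i$ be its defect and let $M^0$ be the disjoint union of the $M^i$.

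For small $h>0$, the Riemann maps of the $M^i$ identify the annulus $\{e^{-h}<|\zeta|<1\}$ with disjoint collars of the $\Sigma^i$ in $M$. Let $c_{i,n}$ be the Fourier coefficients of $u|_{\Sigma^i}$ in these coordinates. The harmonic extension of $u$ to $M^0$ has energy $E^0(u)=2\pi\sum|n||c_{i,n}|^2$. The energy $E(u)$ of its harmonic extension to $M$ lies between the energies obtained with Neumann and with Dirichlet conditions on the inner circles. For $n\ne0$, these multiply the $n$-th term by $\tanh(h|n|)$ and $\coth(h|n|)$ respectively.

Let $p\ge1$ be an integer and let $\eta=\coth(hp)$. On the subspace where $c_{i,n}=0$ for $|n|\le p$, which has codimension $b(2p+1)$, we have $\eta^{-1}E^0\le E\le\eta E^0$. By the min-max principle, the Steklov counting functions $\mathcal N$ of $M$ and $\mathcal N^0$ of $M^0$ satisfy
\[
\mathcal N^0(\tau/\eta)-b(2p+1)\le\mathcal N(\tau)\le\mathcal N^0(\eta\tau)+b(2p+1).
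\]
For large $t$, take $p=\lceil h^{-1}\log t\rceil$, so that $\eta=1+O(t^{-2})$. Integrate over $(1,t)$ against $d\tau/\tau$ and use $\mathcal N^0(\tau)=O(\tau)$. This gives
\[
\delta(t)=\delta_1(t)+\dots+\delta_b(t)+O(\log^2t).
\]
Since $2r-4<-1$, the error term is integrable against $t^{2r-4}dt$. The $\delta_i$ are nonnegative, so the result follows from Theorem \ref{thm:main} applied to each $M^i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:converse}]
For large $k$ we have $|\log(\sigma_k/\sqrt{\lambda_k})|=O(k^{\vartheta-1})$, and only the indices $k=O(t)$ contribute to $\delta(t)$. Hence $\delta(t)=O(t^\vartheta\log t)$, and Theorem \ref{thm:topology} applies when $\vartheta+2r-4<-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:WP}]
The first statement is Theorem \ref{thm:main} with $r=3/2$. By \eqref{eq:weyl}, isospectral simply connected domains have the same perimeter, hence the same defect. A $C^{1,\beta}$ curve with $\beta>1/2$ is of class $H^{3/2}$. A curve with a corner is not, because a function in $H^{1/2}(\T)$ cannot have a jump.
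\end{proof}

\section{Smooth and analytic boundaries}\label{sec:smooth}

We keep the notation of Section \ref{sec:prelim}. Suppose that the numbers $\epsilon_k=|\log(\sigma_k/\sqrt{\lambda_k})|$, $k\ge2$, are summable, and let $P=\prod_{k\ge2}\sigma_k/\sqrt{\lambda_k}$. The $k$-th term $\log_+(t/\sigma_k)-\log_+(t/\sqrt{\lambda_k})$ of $\delta(t)$ is at most $\epsilon_k$ in absolute value. It equals $\log(\sqrt{\lambda_k}/\sigma_k)$ when $k\le t/\kappa$. Therefore
\begin{equation}\label{eq:tail}
|\delta(t)+\log P|\le2\sum_{k>t/\kappa}\epsilon_k.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
\textbf{Necessity}. If $\Sigma$ is smooth, then $\phi$ is a smooth diffeomorphism and $L$ is smooth. If $M$ is a plane domain with real-analytic boundary, both are real-analytic. By Lemma \ref{lem:A}, the numbers $\sigma_k$, $k\geq2$, are the eigenvalues of $N^{1/2}AN^{1/2}=N+R$. By Lemma \ref{lem:L} and $A=SA^{-1}S$, the entries of $R$ decay rapidly, respectively exponentially.

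Let $R_p$ be the part of $R$ with both indices in $[-p,p]$. The operator $N+R_p$ has $2p$ eigenvalues not exceeding $p+\|R\|$, and its other eigenvalues are $p+1,p+1,p+2,p+2,\dots$ Taking $p=\lfloor k/4\rfloor$, we get $|\sigma_k-\sqrt{\lambda_k}|\le\|R-R_p\|$ for large $k$. This is the required decay. By \eqref{eq:tail}, $\delta(t)\to-\log P$, and Theorem \ref{thm:main} with $r=3/2$ forces $P=1$.

\smallskip
\noindent\textbf{Sufficiency in (1)}. By \eqref{eq:tail}, $\delta(t)=O(t^{-\infty})$. By Theorem \ref{thm:main}, $\Sigma$ is of class $H^r$ for every $r$.

\smallskip
\noindent\textbf{Sufficiency in (2)}. Here $\omega=0$. By (1), $\Sigma$ is smooth and $\phi$ is a smooth diffeomorphism. By \eqref{eq:tail}, $\delta(t)\le Ce^{-ct}$ for some $c>0$. We use the fact that the lower bound in Proposition \ref{prop:key} is uniform in $m$.

Let $jk<0$ with $|j|\le|k|$. Take $t=|k|$ and $m$ odd with $t\le m\le t+1$. Then $\mu_{jk}(t)\ge1$ by \eqref{eq:mu}, so $|A_{jk}|^2\le8\kappa^2\Phi_m(t)$. The measure $p_m(u)\,du/u$ has total mass $2m$, and the mass of $(2,\infty)$ is at most $2m\,4^{-m}$. Splitting the integral \eqref{eq:average} at $\tau=t/2$ gives
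\[
|A_{jk}|^2\le Cm\bigl(4^{-m}+e^{-ct/2}\bigr).
\]
Hence $e^{\epsilon N}B$ is Hilbert--Schmidt for some $\epsilon>0$. By \eqref{eq:AB}, the operator $F=S(A-I)$ maps $\dot H^{1/2}$ into real-analytic functions.

The function $g=e^{i\phi}=Ve_1$ satisfies $Jg=g$, that is, $(I-S)g=Fg$. Its Fourier coefficients of negative index therefore decay exponentially. So $\sum_j\hat g(j)\zeta^j$ is holomorphic in an annulus $e^{-\epsilon}<|\zeta|<1$, continuous up to the unit circle, and of modulus one on that circle. By Schwarz reflection, $g$ is real-analytic. Then so are $\psi=\log\phi'$ and $J\psi=S\psi+F\psi$. By \eqref{eq:tangent}, $\gamma$ is real-analytic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hear}]
By \eqref{eq:weyl}, $|\Sigma_1|=|\Sigma_2|$. For any Lipschitz surface, Stirling's formula gives
\[
\sum_{\lambda_k>0}\log_+\frac t{\sqrt{\lambda_k}}=\frac{|\Sigma|}\pi\,t+O(\log t).
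\]
The defects of $M_1$ and $M_2$ thus differ by $O(\log t)$, and the first claim follows from Theorem \ref{thm:topology}. If both surfaces are simply connected, they have the same $\lambda_k$, and Theorems \ref{thm:main} and \ref{thm:smooth} give the other claims.
\end{proof}

\section{Examples and remarks}\label{sec:examples}

\begin{example}\label{ex:square}
The square satisfies \eqref{eq:CGH}, by the computation in \cite[Section 3.1]{GP}, and its boundary is not of class $H^{3/2}$. The range $r<3/2$ in Corollary \ref{cor:converse} therefore cannot be enlarged.
\end{example}

\begin{example}\label{ex:drop}
Let $M$ be a drop-shaped plane domain whose boundary is smooth except for one corner, of angle $\pi/5$. For this angle, the quasi-eigenvalues of \cite{LPPS} are exactly the numbers $\sqrt{\lambda_k}$, so that $\sigma_k-\sqrt{\lambda_k}=O(k^{-\epsilon})$ for some $\epsilon>0$. By \eqref{eq:tail}, $\delta(t)=-\log P+O(t^{-\epsilon})$. Since $\Sigma$ is not of class $H^{3/2}$, Theorem \ref{thm:main} shows that
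\[
\prod_{k\ge2}\frac{\sigma_k}{\sqrt{\lambda_k}}<1.
\]
The corner is detected by the product of all the eigenvalues, although $\sigma_k-\sqrt{\lambda_k}\to0$. This explains why the criterion is stated in terms of $\delta$ rather than individual differences.
\end{example}

\begin{example}
Suppose that $\Sigma$ contains an arc of the graph of a function with derivative $\sum_{j\geq0}2^{-\beta j}\cos(2^jx)$, where $0<\beta<1/2$. This arc is $C^{1,\beta}$ but not of class $H^{1+\beta}$. By Corollary \ref{cor:converse}, $\sigma_k-\sqrt{\lambda_k}$ is not $O(k^\vartheta)$ for any $\vartheta<1-2\beta$, whatever the rest of $M$ looks like. In particular, \eqref{eq:CGH} fails.
\end{example}

\begin{example}\label{ex:cylinder}
The positive Steklov eigenvalues of the flat cylinder $[-h,h]\times\T$ are $1/h$ and the double eigenvalues $n\tanh(hn)$ and $n\coth(hn)$, $n\ge1$. Hence $\delta(t)=\log(ht)+o(1)$. The boundary is smooth, but the integral in \eqref{eq:main} diverges for $r\ge3/2$. The restriction $r<3/2$ in Theorem \ref{thm:topology} is therefore needed.
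\end{example}

\section{Appendix: two elementary estimates}

\begin{proof}[Proof of Lemma \ref{lem:weight}]
By symmetry, assume $|j|\le|k|$. Let $q(t)=\min\{t/|j|,\,1,\,|k|/t\}^{2m}$. We have $(j^m-k^m)^2\le4k^{2m}$, and $(j^m-k^m)^2\geq k^{2m}$ if $jk<0$. By \eqref{eq:mu}, $\mu_{jk}\le16q$ in all cases and $\mu_{jk}\geq q$ if $jk<0$. Moreover,
\[
\int_0^\infty q(t)t^{s-1}dt=\frac{|j|^s}{2m+s}+\int_{|j|}^{|k|}t^{s-1}dt+\frac{|k|^s}{2m-s}.
\]
This gives the lower bound. For the upper bound, use $|j|^{1+s}\le|k|^{1+s}$ and
\[
|j|\int_{|j|}^{|k|}t^{s-1}dt\le\int_0^{|k|}t^sdt=\frac{|k|^{1+s}}{1+s}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sum}]
By symmetry, it is enough to sum over the pairs with $|j|\le|k|$. Let $\nu=1+|n|$, so that $|k|\ge\nu/3$. Each term is at most $|j|^{-1-s}|k|^{-1}$ if $s<0$, and at most $|j|^{-1}|k|^{-1-s}$ if $s>0$. The terms with $|j|\le\nu$ thus contribute $O(\nu^{-1-s})$ in the first case and $O(\nu^{-1-s}\log(1+\nu))$ in the second. In both cases, the remaining terms contribute at most $\sum_{|j|>\nu}|j|^{-2-s}=O(\nu^{-1-s})$.
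\end{proof}

\end{document}
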